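\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{mdframed}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{openquestion}[theorem]{Open Question}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Short}{short}
\DeclareMathOperator{\Long}{long}

\title{\bf A Simple 12-Approximation Algorithm for the\\
Asymmetric Traveling Salesman Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Svensson, Tarnawski and V\'egh proved that a tour of weight at most $506$
times the Held--Karp lower bound can be found in polynomial time for the
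asymmetric traveling salesman problem (ATSP). We give a short, self-contained
proof of their theorem, with $12$ in place of $506$.

The main idea is to split the fractional flow leaving each vertex set into two
halves, according to the weight of the lightest cycle through an edge. On the
lower halves we run the classical cycle-contraction algorithm for
arborescences. On the upper halves we solve one assignment problem. The closed
walks obtained in this way can then be joined greedily. An uneven split
improves the factor to $6+4\sqrt2<11.66$.
\end{abstract}

\medskip\noindent
{\small\textbf{Keywords:} asymmetric traveling salesman problem, approximation
algorithms, Held--Karp relaxation, integrality gap}

\tableofcontents

\section{Introduction}

In the traveling salesman problem we look for a lightest closed walk through
all vertices of a weighted graph. For undirected graphs, the
$3/2$-approximation algorithm of Christofides~\cite{Chr76} and
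Serdyukov~\cite{Ser78} can be stated and analyzed on a page. For directed
graphs, where the problem is called the \emph{asymmetric} traveling salesman
problem (ATSP), a constant factor took four more decades, and the known proofs
are long. The usual benchmark is the value of the standard linear programming
(LP) relaxation, the \emph{Held--Karp lower bound}. No factor below $2$ is
possible against this benchmark~\cite{CGK06}.

Two approaches have been pursued. The first keeps the solution Eulerian and
works towards connectivity. It began with the $\log_2 n$-approximation
algorithm of Frieze, Galbiati and Maffioli~\cite{FGM82} for $n$ vertices, which
computes cycle covers repeatedly. Svensson~\cite{Sve15} reached a constant
factor for node-weighted graphs, and Svensson, Tarnawski and
V\'egh~\cite{STV20} reached the factor $506$ in general. Traub and Vygen
removed one of their reductions and obtained $22+\varepsilon$~\cite{TV22}, and
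later $17+\varepsilon$~\cite{TV25}; theirs is the simplest earlier proof that
we know. Refinements of the same framework gave a factor below $14.7$
(Vygen~\cite{Vyg26}) and then about $12.26$ (Hajiaghayi and Yun~\cite{HY26}).

The second approach, due to Asadpour et al.~\cite{AGM17}, starts from a thin
spanning tree and makes it Eulerian. Recent manuscripts of
OpenAI~\cite{OAI26a,OAI26b} construct trees that are thin enough to yield a
constant factor. That route builds on the work of Anari and Oveis
Gharan~\cite{AO15} and on the solution of the Kadison--Singer
problem~\cite{MSS15}, and its constant is unspecified; see the discussions
in~\cite{HY26,KOY26}.

\medskip
We take the first approach, and show that one suitably chosen cycle cover is
enough.

\begin{theorem}\label{thm:main}
A deterministic polynomial-time algorithm finds, for every instance of ATSP, a
tour whose weight is at most $12$ times the Held--Karp lower bound.
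\end{theorem}

This contains the main theorem of~\cite{STV20}. The factor is also slightly
smaller than the best one that we know of, but our aim is the simplicity of the
proof. The proofs in~\cite{STV20,TV22,TV25,Vyg26,HY26} all rest on four stages:
uncrossing an optimal dual solution to put the weights into a normal form; a
recursive reduction to vertebrate pairs; rounding with witness flows to obtain
subtour covers; and Svensson's algorithm, which computes subtour covers
repeatedly and restarts under the control of a potential function. We need
neither an optimal dual solution, nor vertebrate pairs, nor witness flows, nor
restarts. The only results that we use without proof are the textbook facts
stated in Section~\ref{sec:prelim}.

\subsection{Overview of the approach and outline}

\begin{definition}
An instance of ATSP consists of a strongly connected digraph $G=(V,E)$ and
nonnegative rational edge weights $w$. A \emph{tour} is a closed walk that
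visits all vertices, possibly more than once. The task is to find a tour of
minimum weight.
\end{definition}

Let $r(e)$ be the weight of a lightest cycle through the edge $e$. If $e$ runs
between two components of an Eulerian graph, then we can join them at cost
$r(e)$. On the other hand, a component that \emph{contains} an edge $f$ weighs
at least $r(f)$. So a component containing $f$ can afford to connect itself
along any edge $e$ with $r(e)\le r(f)$: doing so at most doubles its weight.

To exploit this, we split the edges leaving a vertex set at the median of $r$
under the LP solution, into \emph{short} and \emph{long} edges. The short edges
determine how we intend to connect the graph, and the long edges certify that
we can afford it.

In Part~\ref{part:reduce} we make ``afford'' precise, through a relaxation of
ATSP that we call Budgeted Cover. In Part~\ref{part:structure} we contract
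cycles of short edges to obtain a laminar family. We single out \emph{active}
sets in this family, whose diameters add up to at most twice the LP value, and
a path in each of them, its \emph{backbone}. Together the backbones meet every
set of the family. In Part~\ref{part:solve} an assignment problem arranges the
backbones into closed walks. Each backbone is followed by a long edge of its
set or by the backbone of a larger set, and this solves Budgeted Cover.

Several ingredients come from earlier work, and we reprove them in the form
that we need. The charging argument of Section~\ref{sec:connect} is one step of
Svensson's analysis (\cite{Sve15}; see also~\cite[Section~5.1]{STV20}).
Section~\ref{sec:contract} is the arborescence algorithm of Chu and
Liu~\cite{CL65} and Edmonds~\cite{Edm67}, restricted to short edges. Paths that
cross each laminar set at most twice, backbones, and the detour that picks up a
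backbone originate in~\cite{STV20}. Our quantity $D_W$, and the rule of
descending only into the sets that a backbone misses, are adapted from Traub
and Vygen~\cite[Section~4]{TV22}. Cutting a fractional solution at a quantile
is in the spirit of the filtering technique of Lin and Vitter~\cite{LV92}. What
we believe to be new is the split according to $r$, and its use to handle all
levels of the laminar family with a single assignment.

\section{Preliminaries}\label{sec:prelim}

We assume that $|V|\ge2$ and, after scaling, that $w$ is integral. The sets of
edges leaving and entering $S\subseteq V$ are $\delta^+(S)$ and $\delta^-(S)$.
For a function $g$ and a subset $A$ of its domain, $g(A)=\sum_{a\in A}g(a)$.
The weight of a walk counts edges with multiplicity, and a single vertex is a
closed walk of weight zero. A walk \emph{meets} $S$ if it visits a vertex of
$S$, and it \emph{leaves} $S$ each time it uses an edge of $\delta^+(S)$.

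We use the following facts, all of which can be found in~\cite{Sch03}.
\begin{itemize}\itemsep0pt
\item (Euler) A connected directed multigraph in which every vertex has equal
in- and out-degree has a closed walk that uses every edge exactly once.
\item (K\H{o}nig) The edges of an $N$-regular bipartite multigraph can be
partitioned into $N$ perfect matchings.
\item Euler walks, shortest paths, and minimum-weight perfect matchings in
bipartite graphs can be computed in polynomial time.
\end{itemize}

\subsection{Held--Karp Relaxation}

The Held--Karp lower bound is the optimum value of the linear program
\[
\begin{array}{lll}
\text{minimize} & \sum_{e\in E}w(e)x(e)\\[1mm]
\text{subject to} & x(\delta^+(v))=x(\delta^-(v)) & \text{for } v\in V,\\
& x(\delta^+(S))\ge 1 & \text{for } \emptyset\ne S\subsetneq V,\\
& x\ge0.
\end{array}
\]
A rational optimal solution can be found in polynomial time by the ellipsoid
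method~\cite{GLS88}. We fix such a solution $x$ and write $w(x)$ for its value.

\subsection{Short and Long Edges}\label{sec:split}

The \emph{round-trip weight} $r(e)$ of an edge $e=(u,v)$ is the minimum weight
of a closed walk that contains $e$. It is attained by $e$ followed by a
shortest path from $v$ to $u$.

\begin{definition}\label{def:split}
For $\emptyset\ne S\subsetneq V$, list the edges of $\delta^+(S)$ in
nondecreasing order of $r$. Let $\Short(S)$ be the shortest prefix of this list
with $x$-value at least $1/2$. Let $\Long(S)$ consist of the last edge of this
prefix and all later edges.
\end{definition}

The edges before $\Long(S)$ in the list have total $x$-value less than $1/2$,
while $x(\delta^+(S))\ge1$. Hence
\begin{gather}
x(\Short(S))\ge\tfrac12,\qquad x(\Long(S))\ge\tfrac12,\label{eq:half}\\
r(e)\le r(f)\quad\text{for all } e\in\Short(S),\ f\in\Long(S).\label{eq:order}
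\end{gather}
The algorithm computes this split for fewer than $2|V|$ sets.

\part{Reducing ATSP to Budgeted Cover}\label{part:reduce}

In this part we drop the requirement of connectivity. Instead, every closed
walk sets aside a budget, from which it may later buy one cycle.

\section{Budgeted Cover}

\begin{mdframed}
\begin{center}\textbf{Budgeted Cover}\end{center}
\begin{description}
\item[\normalfont\emph{Given:}] An instance $(G,w)$ of ATSP.
\item[\normalfont\emph{Find:}] Closed walks $T_1,\dots,T_k$ and budgets
$b_1,\dots,b_k\ge0$ such that, for every $\emptyset\ne Z\subsetneq V$, there
are an edge $e\in\delta^+(Z)$ and a walk $T_i$ that meets $Z$ with
$r(e)\le b_i$.
\end{description}
\end{mdframed}

We call a solution a \emph{budgeted cover}, and
$\sum_{i=1}^k(w(T_i)+b_i)$ its \emph{price}. The edge $e$ is not required to
touch $T_i$. Taking $Z$ to be a singleton shows that every vertex lies on one
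of the walks.

\section{From Budgets to Connectivity}\label{sec:connect}

\begin{theorem}\label{thm:connect}
A budgeted cover can be turned, in polynomial time, into a tour whose weight is
at most the price of the cover.
\end{theorem}

\begin{proof}
Number the walks so that $b_1\ge\dots\ge b_k$, and let $H$ be the multigraph on
$V$ formed by all their edges. The \emph{index} of a component of $H$ is the
smallest $i$ such that $T_i$ lies in it. Every component has an index, and
different components have different indices.

While $H$ is disconnected, let $Z$ be the vertex set of the component with the
largest index, say $j$. Choose $e\in\delta^+(Z)$ minimizing $r(e)$, and add to
$H$ a closed walk through $e$ of weight $r(e)$. Every walk $T_i$ that meets $Z$
lies in $Z$, and so has $i\ge j$ and $b_i\le b_j$. The cover condition
therefore gives $r(e)\le b_j$. The new walk joins $Z$ to a component of smaller
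index, so $j$ is never an index again.

Thus there are fewer than $k$ iterations, and they add weight at most
$\sum_j b_j$. In the end $H$ is a connected union of closed walks, and we
return an Euler walk of $H$.
\end{proof}

\part{Obtaining a Laminar Structure}\label{part:structure}

The cover condition concerns exponentially many sets $Z$. In this part we use
the short edges to replace them by a laminar family, that is, a family in which
any two sets are nested or disjoint. We then bound the weight of moving inside
its sets.

\section{Contracting Cycles of Short Edges}\label{sec:contract}

We maintain a partition of $V$, initially into singletons, and residual weights
$\bar w$, initially equal to $w$. As long as there are at least two parts, we
perform the following steps.
\begin{enumerate}
\item Go through the parts $S$ that have not yet selected an edge, one at a
time. Let $S$ \emph{select} an edge $e_S\in\Short(S)$ of minimum residual
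weight. Set $y_S=\bar w(e_S)$, and subtract $y_S$ from $\bar w(e)$ for every
$e\in\Short(S)$.
\item Every part $S$ now points to another part, the one containing the head of
$e_S$. Find a cycle of these pointers and replace its parts by their union $W$.
Call these parts the \emph{children} of $W$.
\end{enumerate}
Let $\cL$ be the family of all sets that are parts at some time. It is laminar,
contains $V$ and all singletons, and has fewer than $2|V|$ members. Every
$S\in\cL\setminus\{V\}$ has a selected edge $e_S$; we put $y_V=0$. The children
of a set are cyclically ordered, and the edge selected by each child enters the
next child. The residual weight of an edge $e$ is always an integer between $0$
and $w(e)$, so $y\ge0$ and the procedure takes polynomial time.

\begin{lemma}\label{lem:family}
The family $\cL$ has the following properties.
\begin{enumerate}[\normalfont(a)]\itemsep0pt
\item $y(\cL)\le 2w(x)$.
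\item Every selected edge $e$ satisfies
$w(e)\le\sum_{R\in\cL:\,e\in\delta^+(R)}y_R$.
\item For every $\emptyset\ne Z\subsetneq V$ there is a set $S\in\cL$ with
$S\subseteq Z$ and $e_S\in\delta^+(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
At termination every edge $e$ satisfies
\[
w(e)=\bar w(e)+\sum_{R\in\cL\setminus\{V\}:\ e\in\Short(R)}y_R,
\]
where $\bar w(e)\ge0$, and $\bar w(e)=0$ if $e$ is selected. This gives~(b).
Multiplying by $x(e)$, summing over $e$, and using~\eqref{eq:half}, we get
$w(x)\ge\sum_{R\ne V}y_R\,x(\Short(R))\ge y(\cL)/2$, which is~(a).

For~(c), take a minimal set of $\cL$ that intersects both $Z$ and
$V\setminus Z$. Each of its children is contained in $Z$ or disjoint from $Z$,
and both kinds occur. So in the cyclic order some child $S$ of the first kind
is followed by a child of the second kind.
\end{proof}

\section{Paths in Laminar Sets}

By Lemma~\ref{lem:family}(b), a walk along selected edges pays at most $y_R$
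each time it leaves a set $R\in\cL$. We now show that it never has to pay
twice.

\begin{lemma}\label{lem:paths}
In polynomial time we can find, for all $u,v\in V$, a walk $P_{uv}$ from $u$ to
$v$ along selected edges that leaves every set of $\cL$ at most once and leaves
no set of $\cL$ that contains $v$. In particular, $P_{uv}$ stays inside every
set of $\cL$ that contains both $u$ and $v$.
\end{lemma}

\begin{proof}
We construct the walks by induction on the size of the smallest set $W\in\cL$
that contains $u$ and $v$. If $u=v$, take the single vertex. Otherwise, number
the children $S_1,S_2,\dots$ of $W$ in cyclic order, so that $u\in S_1$ and
$v\in S_j$ with $j>1$. Put $u_1=u$ and $v_j=v$, and write
$e_{S_i}=(v_i,u_{i+1})$ for $i<j$. Then $u_i,v_i\in S_i$, and we let $P_{uv}$
be the concatenation
\[
P_{u_1v_1},\ e_{S_1},\ P_{u_2v_2},\ \dots,\ e_{S_{j-1}},\ P_{u_jv_j}.
\]
By induction, $P_{u_iv_i}$ stays inside $S_i$. So $P_{uv}$ stays inside $W$,
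and a set $R\in\cL$ can be left only if $R\subseteq S_i$ for some $i\le j$.
Such a set can be left only by $P_{u_iv_i}$ or, when $i<j$, by $e_{S_i}$. If
$v_i\notin R$, then $e_{S_i}$ does not leave $R$, and $P_{u_iv_i}$ leaves it at
most once. If $v_i\in R$, then $P_{u_iv_i}$ does not leave $R$, so $R$ is left
once if $i<j$ and never if $i=j$. This last case applies whenever $v\in R$.

The same induction shows that no $P_{uv}$ repeats a vertex, so all these walks
are paths and are built in polynomial time.
\end{proof}

For $W\in\cL$ and a walk $P$, define
\[
\cL_W(P)=\{R\in\cL: R\subsetneq W\text{ and $P$ meets $R$}\},
\qquad
D_W=\max_{u,v\in W}\,y\bigl(\cL_W(P_{uv})\bigr).
\]

\begin{lemma}\label{lem:diam}
Every $W\in\cL$ satisfies
\begin{enumerate}[\normalfont(a)]\itemsep0pt
\item $w(P_{uv})\le D_W$ for all $u,v\in W$, and
\item $r(e_S)\le D_W$ for all $S\in\cL$ with $S\subsetneq W$.
\end{enumerate}
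\end{lemma}

\begin{proof}
The path $P_{uv}$ stays inside $W$, so every set of $\cL$ that it leaves
belongs to $\cL_W(P_{uv})$. It leaves each of them at most once, and
Lemma~\ref{lem:family}(b) gives $w(P_{uv})\le y(\cL_W(P_{uv}))\le D_W$.

For~(b), write $e_S=(v,u)$. Both ends lie in the parent of $S$, and hence in
$W$. Append $e_S$ to $P_{uv}$. The resulting closed walk has the same vertices
as $P_{uv}$. It still leaves every set of $\cL$ at most once, because $e_S$
leaves only sets that contain $v$. The argument for~(a) therefore bounds its
weight by $D_W$.
\end{proof}

\section{Backbones and Active Sets}

The sum of $D_W$ over all $W\in\cL$ may count a value $y_R$ many times. We pass
to a subfamily for which this does not happen.

For $W\in\cL$, let the \emph{backbone} $B_W$ be a path $P_{uv}$ with $u,v\in W$
that attains the maximum in the definition of $D_W$. Go through $\cL$ in order
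of nonincreasing cardinality, and declare a set \emph{active} unless it is met
by the backbone of an earlier active set. Let $\cA$ be the family of active
sets. Note that $V\in\cA$.

\begin{lemma}\label{lem:active}
The active sets have the following properties.
\begin{enumerate}[\normalfont(a)]\itemsep0pt
\item For every $S\in\cL$ there is a set $W\in\cA$ such that $S\subseteq W$ and
$B_W$ meets $S$.
\item $\sum_{W\in\cA}D_W\le y(\cL)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $S$ is active, take $W=S$. Otherwise $S$ is met by the backbone of an
earlier active set $W$. Since $B_W$ stays inside $W$, the sets $S$ and $W$
intersect, and $|S|\le|W|$ implies $S\subseteq W$. This proves~(a).

As $D_W=y(\cL_W(B_W))$, for~(b) it suffices to show that the families
$\cL_W(B_W)$ with $W\in\cA$ are pairwise disjoint. Suppose that $R$ belongs to
the families of two active sets $W$ and $W'$, where $W$ is the earlier one.
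Then $B_W$ meets $R\subseteq W'$, so $W'$ would not have been declared active.
\end{proof}

\part{Solving Budgeted Cover}\label{part:solve}

By Lemma~\ref{lem:family}(c), it is enough that every $S\in\cL\setminus\{V\}$
be met by a walk with budget at least $r(e_S)$. An inactive set is met by the
backbone of an active set $W\supsetneq S$, and a budget of $D_W$ suffices for
it by Lemma~\ref{lem:diam}(b). For the active sets we use the long edges.

\section{Algorithm for Budgeted Cover}

\begin{theorem}\label{thm:cover}
A budgeted cover of price at most $4w(x)+4y(\cL)$ can be found in polynomial
time.
\end{theorem}

The proof relies on the following lemma, which we prove in
Section~\ref{sec:assign}.

\begin{lemma}\label{lem:assign}
In polynomial time we can find a permutation $\pi$ of $\cA$ and, for every
$W\in\cA$, a walk $Q_W$ from a vertex of $W$ to a vertex of $\pi(W)$, such that
\begin{enumerate}[\normalfont(a)]\itemsep0pt
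\item $\sum_{W\in\cA}w(Q_W)\le 2w(x)$, and
\item if $W\ne V$, then $W\subsetneq\pi(W)$ or $Q_W$ begins with an edge of
$\Long(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
For $W\in\cA$, let $p_W\in W$ be the last vertex of $Q_{\pi^{-1}(W)}$, and let
$q_W\in W$ be the first vertex of $Q_W$. Consider a cycle
$\sigma\subseteq\cA$ of the permutation $\pi$, possibly a fixed point. The
walks $Q_W$ with $W\in\sigma$ form a closed walk once we connect $p_W$ to $q_W$
for every $W\in\sigma$. We do so by three paths from Lemma~\ref{lem:paths}: the
path from $p_W$ to the first vertex of $B_W$, then $B_W$ itself, and then the
path from its last vertex to $q_W$. Call the resulting closed walk $T_\sigma$,
and give it the budget
\[
b_\sigma=\sum_{W\in\sigma}\bigl(w(Q_W)+D_W\bigr).
\]
Each of the three paths weighs at most $D_W$ by Lemma~\ref{lem:diam}(a). Hence
\begin{equation}\label{eq:price}
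\sum_\sigma\bigl(w(T_\sigma)+b_\sigma\bigr)
\le 2\sum_{W\in\cA}w(Q_W)+4\sum_{W\in\cA}D_W,
\end{equation}
which is at most $4w(x)+4y(\cL)$ by Lemmas~\ref{lem:assign}(a)
and~\ref{lem:active}(b).

To verify the cover condition, let $\emptyset\ne Z\subsetneq V$.
Lemma~\ref{lem:family}(c) gives a set $S\in\cL$ with $S\subseteq Z$ and
$e_S\in\delta^+(Z)$. Lemma~\ref{lem:active}(a) gives an active set
$W\supseteq S$ whose backbone meets $S$. Let $\sigma$ be the cycle of $\pi$
that contains $W$. Then $T_\sigma$ meets $Z$, and it remains to show that
$r(e_S)\le b_\sigma$.

If $S\subsetneq U$ for some $U\in\sigma$, then $r(e_S)\le D_U\le b_\sigma$ by
Lemma~\ref{lem:diam}(b). Otherwise $W=S\ne V$, and $W$ is not a proper subset
of $\pi(W)$. By Lemma~\ref{lem:assign}(b), $Q_W$ begins with an edge
$f\in\Long(S)$. Join the walks $Q_U$ with $U\in\sigma$ by the direct paths
$P_{p_Uq_U}$. This yields a closed walk through $f$, and its weight is at most
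$b_\sigma$ by Lemma~\ref{lem:diam}(a). Since $e_S\in\Short(S)$,
inequality~\eqref{eq:order} gives $r(e_S)\le r(f)\le b_\sigma$.
\end{proof}

\subsection{The assignment problem}\label{sec:assign}

\begin{proof}[Proof of Lemma~\ref{lem:assign}]
Put $\pi(V)=V$, and let $Q_V$ be a single vertex. We may assume that
$\cA'=\cA\setminus\{V\}$ is nonempty. For $W,W'\in\cA'$, not necessarily
distinct, a \emph{link} from $W$ to $W'$ is
\begin{itemize}\itemsep0pt
\item a walk that begins with an edge of $\Long(W)$ and ends in $W'$, or
\item a single vertex of $W$, provided that $W\subsetneq W'$.
\end{itemize}
The algorithm finds a lightest link for every ordered pair by shortest-path
computations. With the weights of these links, it computes a minimum-weight
perfect matching between two copies of $\cA'$. The matching defines $\pi$ on
$\cA'$, and its links are the walks $Q_W$. Property~(b) holds by the definition
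of a link.

For~(a) we show that a perfect matching of weight at most $2w(x)$ exists. The
following construction is used only in the analysis. Let $M$ be a positive
integer such that $Mx$ is integral, and let $N=\lceil M/2\rceil$. Take $Mx(e)$
copies of every edge $e$. By the LP constraints, this multigraph has an Euler
walk, whose weight is $Mw(x)$. For each $W\in\cA'$ there are at least $N$
copies of edges of $\Long(W)$, by~\eqref{eq:half}. Attach the label $W$ to
exactly $N$ of them. The labels on any one copy are distinct sets of $\cL$ that
contain its tail, so they form a chain.

Read all labels cyclically along the Euler walk, taking the labels on one copy
from smallest to largest. For every occurrence of a label $W$, with next label
$W'$, we specify a link from $W$ to $W'$.
\begin{itemize}
\item If $W$ is not the largest label on its copy, then $W\subsetneq W'$, and
we take a single vertex of $W$.
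\item Otherwise we take the segment of the Euler walk that begins with this
copy and stops just before the next labeled copy. (If only one copy is labeled,
this is the whole walk.) The segment begins with an edge of $\Long(W)$. It ends
at the tail of a copy labeled $W'$, and thus in $W'$.
\end{itemize}
The segments partition the Euler walk, so these links have total weight
$Mw(x)$. Every set of $\cA'$ is the origin of exactly $N$ of them and the
destination of exactly $N$ of them. They therefore form an $N$-regular
bipartite multigraph between the two copies of $\cA'$. By K\H{o}nig's theorem
it splits into $N$ perfect matchings, and the lightest of these has weight at
most $Mw(x)/N\le2w(x)$.
\end{proof}

\section{Assembling the Pieces: Proof of Theorem~\ref{thm:main}}

The algorithm consists of four steps. Each is deterministic, takes polynomial
time, and is executed once.
\begin{enumerate}\itemsep0pt
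\item Solve the Held--Karp relaxation to obtain $x$.
\item Contract cycles of short edges to obtain $\cL$ and $y$, and determine the
backbones and the active sets (Part~\ref{part:structure}).
\item Solve the assignment problem on the active sets, and form a budgeted
cover (Theorem~\ref{thm:cover}).
\item Join the components greedily (Theorem~\ref{thm:connect}).
\end{enumerate}
The resulting tour has weight at most $4w(x)+4y(\cL)$, and this is at most
$12w(x)$ by Lemma~\ref{lem:family}(a).\qed

\paragraph{An uneven split.}
Moving the threshold away from the median gives a slightly better constant.

\begin{theorem}
Theorem~\ref{thm:main} holds with $6+4\sqrt2<11.66$ in place of $12$. In
particular, this number bounds the integrality gap of the Held--Karp
relaxation.
\end{theorem}

\begin{proof}
Let $\theta=\sqrt2-1$, and use the threshold $1-\theta$ in
Definition~\ref{def:split}. A rational number can be compared with this
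threshold exactly in polynomial time. Then~\eqref{eq:order} is unchanged,
and~\eqref{eq:half} becomes $x(\Short(S))\ge1-\theta$ and
$x(\Long(S))\ge\theta$. We used~\eqref{eq:half} twice. In
Lemma~\ref{lem:family}(a) we now get $y(\cL)\le w(x)/(1-\theta)$. In
Lemma~\ref{lem:assign}(a) we take $N=\lceil\theta M\rceil$ and get
$\sum_W w(Q_W)\le w(x)/\theta$. By~\eqref{eq:price}, the tour has weight at
most
\[
\Bigl(\frac2\theta+\frac4{1-\theta}\Bigr)w(x)=(6+4\sqrt2)\,w(x).\qedhere
\]
\end{proof}

\section{Conclusion}

We obtained a constant-factor approximation for ATSP from one run of cycle
contraction, one assignment problem, and a greedy merging step. The constant is
still far from the lower bound of~\cite{CGK06}, and the well-known question
about that bound remains.

\begin{openquestion}
Is the integrality gap of the Held--Karp relaxation for ATSP equal to $2$?
\end{openquestion}

Our proof uses only the feasibility of $x$, and the algorithm consults $x$ only
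to split the edges leaving fewer than $2|V|$ sets. We do not know whether
solving the LP can be avoided.

\begin{openquestion}
Can suitable splits into short and long edges be found by a combinatorial
algorithm, without solving the Held--Karp relaxation?
\end{openquestion}

\end{document}
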